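# The three-dimensional Benjamin–Feir spectrum, uniformly in the depth, and instability on every McLean curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the four small eigenvalues of the water wave equations linearized at a small Stokes wave. The description holds for long-wave perturbations in every horizontal direction and is uniform for depths $h\in[h_0,\infty]$. We deduce that small Stokes waves are modulationally unstable at every depth, including all depths below the Whitham–Benjamin threshold. We also prove that, for every depth and every $p\ge2$, all but finitely many points of the $p$-th McLean curve generate an instability with growth rate of exact order $\varepsilon^p$. No computer assistance is used.

## 1. Setting and results

Gravity is $1$, the period is $2\pi$, and the depth is $h\in(0,\infty]$. Put
$$F(K)=\sqrt K\tanh(h\sqrt K),\quad \omega(k)=\sqrt{F(k^2)},\quad c=\omega(1),\quad c_g=\omega'(1),\quad \gamma=-\omega''(1),$$
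with $F(K)=\sqrt K$ if $h=\infty$. Then $0<c_g\le c$ and $\gamma>0$. In the notation of [BMV2], $\mathtt e_{12}=2c_g$ and $\mathtt e_{22}=4\gamma$. For vectors we write $\omega(\xi)=\omega(|\xi|)$, and $\mathbf e=(1,0)$.

Let $G(\eta)$ be the Dirichlet–Neumann operator. The Stokes wave $(\eta,\psi,c_\varepsilon)$ is the small solution of
$$c_\varepsilon\eta_x+G(\eta)\psi=0,\qquad c_\varepsilon\psi_x-\eta-\frac{\psi_x^2}2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0,\tag{1.1}$$
with $\eta$ even, $\psi$ odd, and $\varepsilon$ the coefficient of $\cos x$ in $\eta$. Let $(V,B)$ be the velocity at the surface. We use the classical expansions (see [BMV2, Theorem 2.1 and Appendix B])
$$\eta=\varepsilon\cos x+O(\varepsilon^2),\quad \psi=\tfrac\varepsilon c\sin x+O(\varepsilon^2),\quad V=\tfrac\varepsilon c\cos x+O(\varepsilon^2),\quad B=\varepsilon c\sin x+O(\varepsilon^2),$$
$$c_\varepsilon=c+c_2\varepsilon^2+O(\varepsilon^3),\qquad c_2=\frac{9-10c^4+9c^8}{16c^7}-\frac{(1-c^4)^2}{8c^3}.\tag{1.2}$$

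Consider perturbations $e^{\lambda t+i(\mu x+\alpha y)}(u,v)(x)$, where $u=\delta\eta$ and $v=\delta\psi-B\,\delta\eta$. Write $\xi=(\mu,\alpha)=r(\cos\theta,\sin\theta)$. The exponents $\lambda$ are the eigenvalues of the operator (see [JRSY, BMR])
$$L_{\xi,\varepsilon}=\begin{pmatrix}iD_\mu\circ q&G_\xi\\-a&iqD_\mu\end{pmatrix}:H^1(\mathbb T)^2\to L^2(\mathbb T)^2,\qquad q=c_\varepsilon-V,\quad a=1-qB_x.$$
Here $D=-i\partial_x$, $D_\mu=D+\mu$, and $G_\xi=e^{-i(\mu x+\alpha y)}G(\eta)e^{i(\mu x+\alpha y)}$. For $\alpha=0$ this operator is conjugate to the operator $\mathcal L_{\mu,\varepsilon}$ of [BMV2].

For $p\ge2$, the $p$-th *McLean curve* [M] is
$$\mathcal M_p=\{\xi\in\mathbb R^2:\ \omega(\xi)+\omega(\xi+p\mathbf e)=pc\}.$$
It is compact. It meets every ray from the origin, because $\omega(p)<pc$.

### Best previously known results

**Longitudinal long waves ($\alpha=0$).** Instability was proved by Bridges–Mielke [BM] for $h_{WB}<h<\infty$, where $h_{WB}\approx1.363$, and by Nguyen–Strauss [NS] for $h=\infty$. Berti, Maspero and Ventura described all four small eigenvalues for $h=\infty$ [BMV1] and for $h$ in compact subsets of $(0,\infty)$ [BMV2]. They treated the critical depth in [BMV3]. The main theorem of [BMV2] does not pass to the limit $h\to\infty$, and it leaves out the regime $h\mu\sim1$ (comment 8 there).

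**Oblique long waves.** Berti–Maspero–Radakovic [BMR] described the four small eigenvalues for $h=\infty$. In finite depth, Jiao–Rodrigues–Sun–Yang [JRSY] proved, using interval arithmetic, that all small Stokes waves are unstable in three dimensions. Their amplitude threshold depends on $\xi$. They point out that their instability is therefore not modulational, and they expect that a modulational one could also be proved.

**Higher resonances.** The first longitudinal isola was obtained in [HY, BMV4]. Berti–Corsi–Maspero–Ventura [BCMV] obtained the $p$-th longitudinal isola for finite depths outside a discrete set depending on $p$. Their coefficient tends to zero as $h\to\infty$. Creedon–Nguyen–Strauss [CNS] treated the purely transverse points of $\mathcal M_3$, apart from finitely many depths. For $h=\infty$, [BMR] gives an instability criterion along each $\mathcal M_p$ and verifies it for $p=2,3$.

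### New results

Define
$$\omega_\pm=\omega(\mathbf e\pm\xi),\qquad \Omega=\frac{\omega_++\omega_-}2-c,\qquad s_*=\frac{\omega_+-\omega_-}2,$$
so that
$$\Omega=\tfrac12(c_g\alpha^2-\gamma\mu^2)+O(r^4),\qquad s_*=c_g\mu+O(r^3).\tag{1.3}$$
Define also
$$\tau=r\tanh(hr),\qquad \kappa=r\coth(hr)-\frac1h,\qquad \nu_h(\xi)=2c_2-\frac{\big(2c+(1-c^4)c_g\big)^2}{4c^3}\,\frac{\mu^2}{\tau-c_g^2\mu^2}.$$
We have $0\le\tau,\kappa\le r$ and $|\partial_r\tau|,|\partial_r\kappa|\le2$. If $h=\infty$, then $\tau=\kappa=r$.

Fix $h_0>0$. We call a family of maps indexed by $h\in[h_0,\infty]$ *uniformly holomorphic* if the maps are holomorphic on a common complex neighbourhood, have a common bound, and depend continuously on $h$. This property is preserved by products, by Cauchy integrals, and by division by a coordinate that divides the map. It is also preserved by inversion and by the implicit function theorem, when the relevant inverses are uniformly bounded.

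A function of $(r,\theta,\varepsilon)$ is *regular* if it has the form $f_h(r,\theta,\varepsilon,\tau,\kappa)$, where $f_h$ is uniformly holomorphic near $\{0\}\times\mathbb T\times\{0\}^3$ and real for real arguments. Regular functions are bounded and Lipschitz, uniformly in $h$.

**Theorem 1 (the four small eigenvalues).** For every $h_0>0$ there are $\delta_0,r_0,\varepsilon_0>0$ with the following property. For all $h\in[h_0,\infty]$, $0<|\xi|<r_0$ and $|\varepsilon|<\varepsilon_0$, the spectrum of $L_{\xi,\varepsilon}$ in $|\lambda|<\delta_0$ consists of four eigenvalues, counted with algebraic multiplicity. Two are purely imaginary:
$$\lambda_0^\pm=i\big(c\mu\pm\sqrt\tau\,(1+O(\varepsilon^2))\big).$$
The other two are
$$\lambda_1^\pm=i\big(c\mu-s_*+\varepsilon^2rg_0\big)\pm\sqrt{-\big(\Omega+\varepsilon^2r^2g_1\big)\big(\Omega+\varepsilon^2g_2\big)},\tag{1.4}$$
where $g_0,g_1,g_2$ are regular and
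$$g_2=\nu_h(\xi)+O(r^2+\varepsilon^2).$$
All constants depend only on $h_0$.

To compare with [BMV2], put $f=(1-c^4)/(2c^{3/2})$. Then
$$\lim_{\mu\to0}\nu_h(\mu,0)=2c_2-\frac{(c^{-1/2}+fc_g)^2}{h-c_g^2}=\frac{9-10c^4+9c^8}{8c^7}-\frac{c^{-1}+hf^2+2c_gfc^{-1/2}}{h-c_g^2}.$$
This is the Whitham–Benjamin function $\mathtt e_{WB}(h)$, with $\mathtt e_{WB}(\infty)=1$. Thus the case $\alpha=0$ gives the eigenvalue formulas of [BMV2], with smaller remainders and constants uniform up to $h=\infty$.

For $\alpha\ne0$, Theorem 1 justifies the formal dispersion relation of Benney–Roskes and Davey–Stewartson [BR, DS]. It also captures the Dysthe-type mean-flow correction (cf. [D, BJ]), as the next corollary shows.

**Corollary 2 (the figure eight, uniformly in depth).** Let $I\subset(0,\infty]$ be a compact set on which $\mathtt e_{WB}>0$, such as $[h_1,\infty]$ with $h_1>h_{WB}$. Take $\alpha=0$ and put $\mu_*=\varepsilon\sqrt{2\mathtt e_{WB}/\gamma}$. For small $\mu,\varepsilon>0$, uniformly in $h\in I$, the eigenvalues $\lambda_1^\pm$ lie off the imaginary axis exactly when $\mu<\bar\mu$, where
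$$\bar\mu^2=\frac{2\varepsilon^2}\gamma\,\nu_h(\mu_*,0)+O(\varepsilon^4),\qquad \max_\mu\operatorname{Re}\lambda_1^+=\frac{\varepsilon^2}2\,\nu_h\Big(\frac{\mu_*}{\sqrt2},0\Big)+O(\varepsilon^4).$$
In particular, for any fixed $H_0>0$ and uniformly for $\varepsilon h\in[H_0,\infty]$,
$$\max_\mu\operatorname{Re}\lambda_1^+=\tfrac12\varepsilon^2-\varepsilon^3\coth(2\varepsilon h)+O(\varepsilon^4).$$

**Theorem 3 (modulational instability at every depth).** For every $h_0>0$ there is $\varepsilon_1>0$ with the following property. Fix $h\in[h_0,\infty]$ and $0<\varepsilon<\varepsilon_1$. Then every sufficiently small circle $|\xi|=r$ contains an open arc on which $\operatorname{Re}\lambda_1^+>0$. These unstable eigenvalues tend to $0$ as $r\to0$.

This proves the modulational instability expected in [JRSY]. It includes the depth $h\approx0.38$, where the formal leading-order theory [H, DS] finds no unstable direction.

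**Theorem 4 (every McLean curve, at every depth).** Let $h\in(0,\infty]$ and $p\ge2$. For all but finitely many $\xi_0=(\mu_0,\alpha_0)\in\mathcal M_p$, there are a constant $C_p(\xi_0)>0$ and a real-analytic function $\alpha(\varepsilon)=\alpha_0+O(\varepsilon^2)$ with the following property. For small $\varepsilon>0$, the operator $L_{(\mu_0,\alpha(\varepsilon)),\varepsilon}$ has an eigenvalue $\lambda$ with
$$\operatorname{Re}\lambda=C_p(\xi_0)\,\varepsilon^p+O(\varepsilon^{p+1}),\qquad \operatorname{Im}\lambda=c\mu_0+\omega(\xi_0)+O(\varepsilon^2).$$

Theorem 4 has no exceptional depths, and it covers the deep-water cases $p\ge4$ not verified in [BMR]. The points with $\alpha_0=0$ are among those excluded, so it makes no claim about purely longitudinal isolas. None of our estimates is claimed to be uniform as $h\to0$.

**Methods and credit.** There are two new ingredients. First, we treat $\tau$ and $\kappa$ as independent variables, which removes the non-uniformity in $h$. Second, we continue the $p$-th coupling coefficient analytically beyond the real McLean curve, to a limit where a single term dominates.

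Several other ideas are borrowed. The use of the generalized kernel comes from [NS, BMV1]. Polar analyticity, the separation of the singular symbol $|\xi|$ in deep water, and continuation along the real McLean curves appear in [BMR]. The observation that only maximal harmonics enter the coupling coefficient is from [BCMV]. Identity (2.3) below is the device of Craig–Sulem [CS].

## 2. Reduction to a scalar problem

Write $\phi_k=e^{ikx}$, $K_k=|\xi+k\mathbf e|^2$ and $F_k=F(K_k)$, so that $F_0=\tau$. For an operator $T$, let $T(k,l)$ be the coefficient of $\phi_k$ in $T\phi_l$.

### 2.1 The Dirichlet–Neumann operator

Let $d=h_0/2$. Solving Laplace's equation explicitly below $z=-d$ shows that $G_\xi v=(\varphi_z-i\eta_xD_\mu\varphi)|_{z=\eta}$, where
$$\varphi_{zz}=(D_\mu^2+\alpha^2)\varphi\ \ \text{in }-d<z<\eta,\qquad \varphi|_{z=\eta}=v,\qquad (\varphi_z-\Lambda\varphi)|_{z=-d}=0.\tag{2.1}$$
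Here $\Lambda$ is the Fourier multiplier with symbol $\Lambda_k=\sqrt{K_k}\tanh((h-d)\sqrt{K_k})$. The subtraction formula for $\tanh$ gives
$$\Lambda_0=\frac{\tau-r\tanh(dr)}{1-\tau r^{-1}\tanh(dr)}.$$
This is a holomorphic function of $(\tau,r^2)$ near $0$ which does not involve $h$. We use it to define $G_{\xi,\tau}(\eta)$ with $\tau$ an *independent* parameter.

**Lemma 5.** The map $(\xi,\tau,\eta)\mapsto G_{\xi,\tau}(\eta)$ is uniformly holomorphic near $0\in\mathbb C^3\times H^{7/2}$, with values in $\mathcal L(H^\sigma,H^{\sigma-1})$ for $\frac12\le\sigma\le\frac72$. For fixed $h$, the operator $G_\xi(\eta)$ is likewise holomorphic near $(\xi_0,0)$, for any real $\xi_0$ with $\alpha_0\neq0$.

*Proof.* For $k\ne0$, the functions $\Lambda_k/|k|$ are holomorphic near $\xi=0$, bounded, and continuous in $h\in[h_0,\infty]$, all uniformly in $k$. Hence $\Lambda$ is a uniformly holomorphic family of first-order multipliers in $(\xi,\tau)$.

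Flatten the domain by $z=\zeta+(1+\zeta/d)e^{\zeta|D|}\eta$. Then (2.1) becomes a divergence-form problem on $\Sigma=\mathbb T\times(-d,0)$. Its coefficients depend holomorphically on $(\xi,\eta)$, with values in the algebra $H^3(\Sigma)$.

At $(\xi,\tau,\eta)=0$ this is Laplace's equation with Dirichlet data on top and Neumann data on the bottom. That problem does not depend on $h$. It defines an isomorphism both in its variational $H^1$ form and in $H^4(\Sigma)$. A Neumann series and the conormal trace give the claim for $\sigma=\frac12$ and $\sigma=\frac72$. Interpolation gives the remaining $\sigma$.

If $\alpha_0\ne0$, every $\Lambda_k$ is holomorphic near $\xi_0$ and nonnegative at $\xi_0$. The flat problem is again an isomorphism, and the same argument applies. ∎

For $|k|\ge2$ we have $\tanh(hk)/k\le\frac12\tanh(2h)=c^2/(1+c^4)$. Hence
$$c^2k^2-F(k^2)\ge\frac{c^6}{1+c^4}\,k^2.\tag{2.2}$$
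Up to sign, the left side is the determinant of the linearization of (1.1) on the $k$-th harmonic. On the first harmonic, the determinant has a simple zero as a function of the speed, with derivative of modulus $2c$.

The usual Lyapunov–Schmidt construction for (1.1), as a map from $H^{7/2}$ to $H^{5/2}$, is therefore uniform in $h$. So the Stokes wave is uniformly holomorphic in $\varepsilon$, and so are $q,a\in H^{3/2}$. By uniqueness, replacing $\varepsilon$ by $-\varepsilon$ translates the wave by $\pi$.

The coefficient of $\varepsilon^j$ in each of $\eta,\psi,q,a^{-1}$ is a trigonometric polynomial of degree at most $j$. This standard fact follows by induction from (1.1), because the Taylor terms of $G$ are built from products and Fourier multipliers (see also [BCMV]).

Finally, let $y_k(z)=\cosh(\sqrt{K_k}z)+F_k\sinh(\sqrt{K_k}z)/\sqrt{K_k}$. The function $y_k(z)\phi_k$ satisfies the equation and the bottom condition in (2.1), also when $F_0=\tau$ is independent. Thus
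$$G\big[y_k(\eta)\phi_k\big]=\big(y_k'(\eta)-i(k+\mu)\eta_xy_k(\eta)\big)\phi_k.\tag{2.3}$$
Write $G=\sum_j\varepsilon^jG_j$. Comparing powers of $\varepsilon$ in (2.3) shows inductively that $G_j(k,l)=0$ for $|k-l|>j$. It also gives
$$G_0(k,k)=F_k,\qquad G_1(k,k)=0,\qquad G_1(k+1,k)=\tfrac12(K_k+k+\mu-F_kF_{k+1}).$$

### 2.2 The pencil

Put $\lambda=i(c\mu-s)$ and
$$A=s+cD+(q-c)D_\mu,\qquad A^\dagger=s+cD+D_\mu\circ(q-c),\qquad T=G-A^\dagger a^{-1}A:H^1\to H^{-1}.$$
As operators from $L^2\times H^1$ to $H^{-1}\times L^2$,
$$L-\lambda=\begin{pmatrix}iA^\dagger&G\\-a&iA\end{pmatrix}=\begin{pmatrix}1&-iA^\dagger a^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&T\\-a&0\end{pmatrix}\begin{pmatrix}1&-ia^{-1}A\\0&1\end{pmatrix}.\tag{2.4}$$
If $(u,v)\in L^2\times H^1$ and $(L-\lambda)(u,v)\in L^2\times L^2$, the first row shows that $u\in H^1$. So eigenvectors and Jordan chains are the same in these spaces as in the original ones. For the same reason, $\lambda$ is in the resolvent set whenever $T$ is invertible.

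Suppose the compression of $T$ to the complement of finitely many Fourier modes is invertible. Block elimination and (2.4) then show that the spectrum is the zero set of the determinant of the Schur complement of $T$ on those modes. Algebraic multiplicities equal the orders of the zeros, since holomorphic invertible factors preserve multiplicities [GS].

For real parameters, $T$ is symmetric and commutes with $v(x)\mapsto\overline{v(-x)}$. Its Fourier matrix is therefore real and symmetric, and so are its Schur complements.

Write $T=\sum_j\varepsilon^jT_j$ and $s_k=s+ck$. By (1.2),
$$q-c=-\varepsilon c^{-1}\cos x+O(\varepsilon^2),\qquad a^{-1}=1+\varepsilon c^2\cos x+O(\varepsilon^2).$$
Consequently
$$T_j(k,l)=0\ \text{ for }|k-l|>j,\qquad T_0(k,k)=d_k:=F_k-s_k^2,\qquad T_1(k,k)=0,\tag{2.5}$$
$$2T_1(k+1,k)=K_k+k+\mu-F_kF_{k+1}-c^2s_ks_{k+1}+\frac{(k+1+\mu)s_k+(k+\mu)s_{k+1}}c.\tag{2.6}$$

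## 3. Proof of Theorem 1 and Corollary 2

### Step 1. A $3\times3$ matrix

By (2.2), the compression of $T$ to the modes $|k|\ge2$ is uniformly invertible near $(s,\xi,\tau,\varepsilon)=0$. The Schur complement on the modes $0,\pm1$ is therefore uniformly holomorphic.

The projection of the even function $V$ on these three modes is a multiple of
$$b_1=\frac{\phi_1+\phi_{-1}}{\sqrt2}+\chi(\varepsilon)\phi_0,\qquad \chi=\frac{\hat V_0}{\sqrt2\,\hat V_1}.$$
By (1.2) and the translation symmetry, $\chi$ is uniformly holomorphic and odd. Put $b_2=(\phi_1-\phi_{-1})/\sqrt2$ and $b_0=\phi_0$. Let $M=(M_{ij})$ be the symmetric matrix of the Schur complement, viewed as a form, in the basis $b_0,b_1,b_2$. The term $\chi\phi_0$ changes neither $\det M$ nor the Schur complement of the entry $M_{00}$.

**Lemma 6.** Let $\rho=|s|+|\xi|$ and $\ell=2\mu+(1-c^4)s/c$. With $\tau$ independent,
$$\begin{aligned}
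M_{11}&=\tfrac12(d_1+d_{-1})+\varepsilon^2O(\rho^2),& M_{10}&=\varepsilon\,O(\rho^2),\\
M_{12}&=\tfrac12(d_1-d_{-1})+\varepsilon^2O(\rho),& M_{20}&=\varepsilon\big(\ell/\sqrt2+O(\rho|\tau|+\rho|\varepsilon|^2)\big),\\
M_{22}&=\tfrac12(d_1+d_{-1})+\varepsilon^2\big(4cc_2+O(\rho^2+|\varepsilon|^2)\big),\quad& M_{00}&=\tau-s^2+\varepsilon^2O(|\tau|+\rho^2).
\end{aligned}$$

*Proof.* The values at $\varepsilon=0$ follow from (2.5). We use five further facts.

(a) Reflection in $x$ conjugates $T(s,\xi)$ to $T(-s,-\xi)$. So $M_{12}$ and $M_{20}$ are odd in $(s,\xi)$, and the other entries are even. Translation by $\pi$ shows that $M_{10}$ and $M_{20}$ are odd in $\varepsilon$, and the other entries are even.

(b) At $\rho=\tau=0$ we have $T\phi_0=0$, so $M_{00}=0$.

(c) Differentiating (1.1) in $x$ gives $L_{0,\varepsilon}(\eta_x,V)=0$. Hence $TV=0$ at $\rho=\tau=0$. The harmonic extension of $V$ is the $x$-derivative of the periodic velocity potential, so it has zero mean on $z=-d$. It therefore solves (2.1) at $\xi=0$ for *every* $\tau$. Thus $M_{11}=M_{10}=0$ at $\rho=0$, for every $\tau$.

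(d) At $\rho=0$, the operator $T$ preserves odd functions. Their extensions have zero mean, so $M_{22}$ does not depend on $\tau$ there. We compute it at $\tau=0$.

Differentiating (1.1) in $\varepsilon$ gives
$$L_{0,\varepsilon}(u_1,v_1)=-c_\varepsilon'\,(\eta_x,V),$$
where $c_\varepsilon'=\partial_\varepsilon c_\varepsilon$, $u_1=\partial_\varepsilon\eta$, and $v_1=\partial_\varepsilon\psi-Bu_1=c^{-1}\sin x+O(\varepsilon)$ is odd. Since $\lambda=-is$ at $\xi=0$, the factorization (2.4) yields
$$T(s)\big[c_\varepsilon'V+isv_1\big]=O(s^2).$$
The projections of $V$ and $iv_1$ are $\varepsilon(1+O(\varepsilon))b_1/(\sqrt2c)$ and $(1+O(\varepsilon))b_2/(\sqrt2c)$. The terms of order $s$ in the $b_2$ component therefore give
$$M_{22}=-\varepsilon c_\varepsilon'\,\partial_sM_{12}\,(1+O(\varepsilon))\quad\text{at }s=0.$$
Here $\partial_sM_{12}=-2c+O(\varepsilon^2)$. By (1.2) and evenness in $\varepsilon$, we get $M_{22}=4cc_2\varepsilon^2+O(\varepsilon^4)$ at $\rho=0$.

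(e) Formula (2.6) gives
$$2T_1(\pm1,0)=\pm\ell+r^2-\tau F_{\pm1}-c^2s^2+2\mu s/c.$$
So the coefficient of $\varepsilon$ in $M_{20}$ is $\big(\ell-\frac12\tau(F_1-F_{-1})\big)/\sqrt2$.

Taylor's formula and (a)–(e) give the six estimates. ∎

At $(\xi,\tau,\varepsilon)=0$ we have $\det M=s^4(4c^2-s^2)$. Choose $\delta_0$ small, and then $r_0,\varepsilon_0$ small. By Rouché's theorem there are exactly four eigenvalues in $|\lambda|<\delta_0$. It remains to locate them.

### Step 2. The imaginary pair

Now let $\tau=r\tanh(hr)$. We have $r^2/\tau=1/h+\kappa\le1/h+r$ and $c_g^2/h\le\tanh(h_0)/h_0<1$. After decreasing $r_0$, there is therefore $\delta=\delta(h_0)>0$ such that
$$(c_g+2\delta)^2r^2\le(1-2\delta)\tau.\tag{3.1}$$

Let $s$ be real with $|s^2-\tau|\le\delta\tau$. By (3.1), the quantities $\rho$ and $|s-c_g\mu|$ are both comparable to $\sqrt\tau$. Since
$$M_{12}=2c(c_g\mu-s)+O(\rho^2+\varepsilon^2\rho),$$
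the quantity $M_{12}^2-M_{11}M_{22}$ is comparable to $\tau$. Lemma 6 then gives
$$\frac{\det M}{M_{11}M_{22}-M_{12}^2}=M_{00}-\frac{M_{10}^2M_{22}-2M_{10}M_{20}M_{12}+M_{20}^2M_{11}}{M_{11}M_{22}-M_{12}^2}=\tau-s^2+O(\varepsilon^2\tau).$$
This function is real. By the intermediate value theorem it has real zeros $s=\pm\sqrt\tau(1+O(\varepsilon^2))$. They give $\lambda_0^\mp$.

### Step 3. A regular $2\times2$ matrix

Put $s=s_*+rw$ with $w\in\mathbb C$, $|w|\le\delta$. In this step and the next, regular functions may also depend holomorphically on $w$ near this disc.

By (1.3) and (3.1), $|s|^2\le(1-2\delta)\tau$ for small $r$. So the zeros from Step 2 lie outside this region. Each holomorphic term $O(\rho^j)$ in Lemma 6 becomes $r^j$ times a regular function. Using $r^2/\tau=1/h+\kappa$, we obtain
$$M_{00}=\tau Z,\qquad Z=1-\Big(\frac1h+\kappa\Big)\Big(\frac sr\Big)^2+\varepsilon^2\cdot(\text{regular}),\qquad |Z|\ge\delta.$$
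Hence $r^2/M_{00}=(1/h+\kappa)/Z$ is regular.

Let $N_{ij}=M_{ij}-M_{i0}M_{j0}/M_{00}$ for $i,j\in\{1,2\}$. This is the Schur complement of $T$ on the modes $\pm1$, in the basis $(\phi_1\pm\phi_{-1})/\sqrt2$. By Lemma 6,
$$N=\frac12\begin{pmatrix}d_1+d_{-1}&d_1-d_{-1}\\d_1-d_{-1}&d_1+d_{-1}\end{pmatrix}+\varepsilon^2\begin{pmatrix}r^2n_{11}&rn_{12}\\rn_{12}&n_{22}\end{pmatrix}$$
with regular $n_{ij}$. Moreover $M_{20}^2=\varepsilon^2\big(\ell^2/2+O(r^2\tau+r^2\varepsilon^2)\big)$ and $M_{00}=(\tau-s^2)(1+O(\varepsilon^2))$. Since $r^2=O(\tau)$, it follows that
$$n_{22}=4cc_2-\frac{\ell^2}{2(\tau-s^2)}+O(r^2+\varepsilon^2).\tag{3.2}$$

Next, $d_{\pm1}=(\Omega\mp rw)(\omega_\pm+c\pm s)$. Let $J$ act on $\phi_{\pm1}$ as multiplication by $(\omega_\pm+c\pm s)^{-1/2}$. These two factors are exchanged by $(s,\xi)\mapsto(-s,-\xi)$. So in our basis, $J$ has diagonal entries $(2c)^{-1/2}+O(r^2)$ and off-diagonal entries $O(r)$. Therefore
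$$W(w):=\begin{pmatrix}r^{-1}&0\\0&1\end{pmatrix}JNJ\begin{pmatrix}r^{-1}&0\\0&1\end{pmatrix}=\begin{pmatrix}\Omega/r^2&-w\\-w&\Omega\end{pmatrix}+\varepsilon^2R(w),\tag{3.3}$$
where $R$ is symmetric and regular, and $R_{22}=n_{22}/(2c)+O(r^2)$. At $w=0$ we have $s=c_g\mu+O(r^3)$, so (3.2) gives
$$R_{22}(0)=\nu_h(\xi)+O(r^2+\varepsilon^2).\tag{3.4}$$

### Step 4. Exact factorization

On $|w|\le\delta$ we have $\det W=-w^2+O(r^2+\varepsilon^2)$. So $\det W$ has exactly two zeros there. Let $\varpi(w)$ be the monic quadratic with these zeros. The contour integrals for the power sums of the zeros show that the two lower coefficients of $\varpi$ are regular and $O(r^2+\varepsilon^2)$.

The remainder of $R$ on division by $\varpi$ is
$$R^0+wR^1=\frac1{2\pi i}\oint_{|z|=\delta}\frac{R(z)}{\varpi(z)}\,\frac{\varpi(z)-\varpi(w)}{z-w}\,dz.$$
The matrices $R^0,R^1$ are regular and symmetric, and
$$R^0=R(0)+O(|\varpi(0)|).\tag{3.5}$$
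Put
$$S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad X=\operatorname{diag}(\Omega/r^2,\Omega)+\varepsilon^2R^0,\qquad H=S-\varepsilon^2R^1.$$
Then $W\equiv X-wH$ modulo $\varpi$. The quadratic $\det(X-wH)$ is thus divisible by $\varpi$. Its leading coefficient is $\det H\ne0$, so it has the same zeros as $\varpi$.

Define $E=(SH)^{-1/2}$ by the binomial series. Then $E=I+\varepsilon^2\cdot(\text{regular})$. Since $(SH)^TH=H(SH)$, we have $E^THE=HE^2=S$. Also
$$E^TXE=\begin{pmatrix}\Omega/r^2+\varepsilon^2g_1&-\varepsilon^2g_0\\-\varepsilon^2g_0&\Omega+\varepsilon^2g_2\end{pmatrix},\tag{3.6}$$
which defines regular functions $g_0,g_1,g_2$. The lower right entry is
$$E_{12}^2X_{11}+2E_{12}E_{22}X_{12}+E_{22}^2X_{22}=X_{22}+O(\varepsilon^2r^2+\varepsilon^4).$$
By (3.4) and (3.5), $g_2=\nu_h(\xi)+O(r^2+\varepsilon^2)$.

The two zeros solve $\det(E^TXE-wS)=0$, that is,
$$(w+\varepsilon^2g_0)^2=(\Omega/r^2+\varepsilon^2g_1)(\Omega+\varepsilon^2g_2).$$
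Substituting in $\lambda=i(c\mu-s_*-rw)$ gives (1.4). Theorem 1 is proved. ∎

### Proof of Corollary 2

Write $\nu(\mu)=\nu_h(\mu,0)$. With $y=\mu\coth(h\mu)$, we have $\mu^2/(\tau-c_g^2\mu^2)=y/(1-c_g^2y)$. By (3.1), $\nu$ is uniformly Lipschitz, and $\nu(0^+)=\mathtt e_{WB}$.

The first factor under the root in (1.4) is $-\frac12\gamma\mu^2(1+O(\mu^2+\varepsilon^2))$, which is negative. The second factor is
$$-\tfrac12\gamma\mu^2+\varepsilon^2\nu(\mu)+O\big((\mu^2+\varepsilon^2)^2\big).$$
For a large constant $C$, it is positive when $\mu\le\varepsilon/C$ and negative when $\mu\ge C\varepsilon$. In between, its derivative is $-\gamma\mu+O(\mu^3+\varepsilon^2)<0$, because $g_2$ is regular. So it has a unique zero $\bar\mu$, and $\bar\mu=\mu_*+O(\varepsilon^2)$. Substituting this back gives the formula for $\bar\mu^2$.

For $\mu\le\bar\mu$ put $t=\frac12(\gamma\mu^2-\varepsilon^2\mathtt e_{WB})$. Then $|\mu-\mu_*/\sqrt2|=O(|t|/\varepsilon)$, and
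$$\begin{aligned}(\operatorname{Re}\lambda_1^+)^2&=\tfrac14\varepsilon^4\nu(\mu)^2-\tfrac14\big(\gamma\mu^2-\varepsilon^2\nu(\mu)\big)^2+O(\varepsilon^6)\\&=\tfrac14\varepsilon^4\nu(\mu_*/\sqrt2)^2-t^2+O(\varepsilon^3|t|+\varepsilon^6).\end{aligned}$$
Maximizing over $t$ gives the formula for the growth rate.

If $\varepsilon h\ge H_0$, then $c,c_g,\gamma,c_2$ differ from $1,\frac12,\frac14,\frac12$ by exponentially small amounts. Hence $\mu_*/\sqrt2=2\varepsilon+O(\varepsilon^2)$ and $\nu(\mu_*/\sqrt2)=1-2\varepsilon\coth(2\varepsilon h)+O(\varepsilon^2)$. ∎

## 4. The McLean curves

Fix $h\in(0,\infty]$ and $p\ge2$. Constants in this section may depend on both.

### 4.1 The coupling coefficient

Suppose that $d_k\ne0$ for all $k\ne0,p$. Since $d_k\sim-c^2k^2$, the Schur complement $\mathcal N$ of $T$ on the modes $0,p$ is defined for small $\varepsilon$.

Expand it in a Neumann series. The entry $\mathcal N(p,0)$ is a sum over paths from $0$ to $p$. By (2.5), a factor $T_j$ changes the mode by at most $j$. Hence no path has total order less than $p$, and in a path of order $p$ each $T_j$ raises the mode by exactly $j$. Thus
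$$\mathcal N(0,0)=d_0+O(\varepsilon^2),\qquad \mathcal N(p,p)=d_p+O(\varepsilon^2),\qquad \mathcal N(p,0)=\varepsilon^p\beta_p+O(\varepsilon^{p+1}),\tag{4.1}$$
where
$$\beta_p=\sum_{n=1}^p(-1)^{n-1}\sum_{0=k_0<\dots<k_n=p}\frac{\prod_{i=1}^nT_{k_i-k_{i-1}}(k_i,k_{i-1})}{\prod_{i=1}^{n-1}d_{k_i}}.\tag{4.2}$$

For $\xi\in\mathcal M_p$ take $s=-\omega(\xi)\in[-pc,0]$, so that $d_0=d_p=0$. We use $s$ as the parameter on the curve.

Let $\mathcal K(s)=F^{-1}(s^2)$. This function is real-analytic on $\mathbb R$. Indeed, for finite $h$, $F$ is analytic with $F'>0$ on $[0,\infty)$, and for $h=\infty$ we have $\mathcal K(s)=s^4$. In all cases $\mathcal K(s)-s^4$ decays exponentially as $|s|\to\infty$.

On $\mathcal M_p$ we have $K_0=\mathcal K(s)$ and $K_p=\mathcal K(s+pc)$. Therefore
$$\mu=\frac{\mathcal K(s+pc)-\mathcal K(s)-p^2}{2p},\qquad K_k=\mathcal K(s)+2k\mu+k^2,\qquad \alpha^2=\mathcal K(s)-\mu^2.\tag{4.3}$$
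In particular, each $s$ corresponds to at most two points of $\mathcal M_p$.

We now use (4.3) to define $\mu$, $K_k$ and $F_k=F(K_k)$ as functions of real $s$, *including values for which $\alpha^2<0$*. As $|s|\to\infty$, for each fixed $k$,
$$\mu=2cs^3+3pc^2s^2+O(|s|),\qquad K_k-s_k^4=6c^2k(p-k)s^2+O(|s|).\tag{4.4}$$
Since $F_k-\sqrt{K_k}$ is exponentially small, it follows that
$$d_k=F_k-s_k^2=3c^2k(p-k)+O(|s|^{-1}).\tag{4.5}$$

**Proposition 7.** On each of the half-lines $s\ge-pc/2$ and $s\le-pc/2$, formula (4.2) defines a function $\beta_p(s)$ that extends meromorphically to a neighbourhood of that closed half-line. As $|s|\to\infty$,
$$\beta_p(s)=\frac{(-1)^{p-1}\,2^p}{(3c^2)^{p-1}\,((p-1)!)^2}\;s^{4p}\,\big(1+O(|s|^{-1})\big).\tag{4.6}$$
In particular, $\beta_p$ has only finitely many zeros in $[-pc,0]$.

*Proof.* **The numerators.** Let $0\le k\le k+j\le p$. We claim that $G_j(k+j,k)$ is a polynomial in $\mu$ and the $K_l,F_l$ with $k\le l\le k+j$. We also claim that this polynomial is $O(|s|^{2j+2})$ under the substitution (4.3). For $j=0$ it is $F_k=O(s^2)$.

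The derivatives of $y_k$ at zero are $y_k^{(2m)}(0)=K_k^m$ and $y_k^{(2m+1)}(0)=K_k^mF_k$. Hence $y_k^{(n)}(0)=O(|s|^{2n})$. Let $Y_{k,n}$ be the coefficient of $\varepsilon^n\phi_n$ in $y_k(\eta)$. It is a polynomial in $K_k,F_k$ of size $O(|s|^{2n})$, and $Y_{k,0}=1$.

Take the coefficient of $\varepsilon^j\phi_{k+j}$ in (2.3). The left side gives
$$G_j(k+j,k)+\sum_{n=1}^jG_{j-n}(k+j,k+n)\,Y_{k,n}.$$
The right side gives a polynomial in $\mu,K_k,F_k$ of size $O(|s|^{2j+2})+O(|s|^3|s|^{2j-2})$. Both claims follow by induction on $j$.

The entries of the Taylor coefficients of $A^\dagger a^{-1}A$ are polynomials of degree at most two in $(s,\mu)$, so they are $O(s^6)$. Therefore
$$T_j(k+j,k)=O(|s|^{2j+2})=O(|s|^{4j-2})\qquad\text{for }j\ge2.\tag{4.7}$$
For $j=1$ we use (2.6). There $K_k-F_kF_{k+1}=O(|s|^3)$, and the last term is $2\mu s/c+O(|s|^3)$. By (4.4),
$$T_1(k+1,k)=2s^4+O(|s|^3).\tag{4.8}$$

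**The asymptotics.** By (4.5), the denominators in (4.2) have nonzero limits. By (4.7) and (4.8), every path with a step of length at least two contributes $O(|s|^{4p-2})$. The one remaining path is $0,1,\dots,p$. It gives (4.6), since $\prod_{k=1}^{p-1}k(p-k)=((p-1)!)^2$.

**Meromorphy.** We have shown that $\beta_p$ is a rational function of $s,\mu$ and the $K_l,F_l$ with $0\le l\le p$. The functions $\mu$, $K_l$, $F_0=s^2$ and $F_p=(s+pc)^2$ are real-analytic on $\mathbb R$. It remains to consider $F_l$ for $0<l<p$.

If $h<\infty$, then $F$ is meromorphic on $\mathbb C$ and $K_l$ is nonconstant. So $F_l$ is meromorphic near $\mathbb R$.

If $h=\infty$, put $t=l/p$. By (4.3) and the Cauchy–Schwarz inequality,
$$K_l=(1-t)s^4+t(s+p)^4-t(1-t)p^2\ge t(1-t)\Big[\big(s^2+(s+p)^2\big)^2-p^2\Big]\ge t(1-t)\Big(\frac{p^4}4-p^2\Big).$$
For $p\ge3$ this is positive, so $F_l=\sqrt{K_l}$ is real-analytic. For $p=2$ we have $F_1=|s+1|\sqrt{(s+1)^2+6}$, which extends analytically across $s=-1$ from either side.

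By (4.5), no denominator vanishes identically on either half-line. So $\beta_p$ is meromorphic as claimed. By (4.6) it does not vanish identically on either half-line, so its zeros are isolated. ∎

### 4.2 Proof of Theorem 4

Remove from $\mathcal M_p$ the following points.

1. **Points with $\alpha=0$.** The analytic function $\mathcal K(s)-\mu(s)^2$ is asymptotic to $-4c^2s^6$. It therefore has finitely many zeros in $[-pc,0]$.
2. **Points with $d_k=0$ for some $k\ne0,p$.** Since $\mathcal M_p$ is compact, only finitely many $k$ can occur. On $\mathcal M_p$, the equation $d_k=0$ is equivalent to $K_k(s)-\mathcal K(s+ck)=0$. This function is real-analytic, and it is not identically zero by (4.4).
3. **The remaining points with $\beta_p=0$.** There are finitely many, by Proposition 7.

We have removed finitely many points. Let $\xi_0$ be any other point of $\mathcal M_p$. Put $\omega_0=\omega(\xi_0)$ and $\omega_p=\omega(\xi_0+p\mathbf e)$, and fix $\mu=\mu_0$.

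By Lemma 5, $\mathcal N$ is holomorphic in $(s,\alpha,\varepsilon)$ near $(-\omega_0,\alpha_0,0)$. At that point,
$$\frac{\partial\big(\mathcal N(0,0),\mathcal N(p,p)\big)}{\partial(s,\alpha)}=\begin{pmatrix}2\omega_0&2\alpha_0F'(K_0)\\-2\omega_p&2\alpha_0F'(K_p)\end{pmatrix}.$$
This matrix is invertible, because $\alpha_0\ne0$ and $F'>0$. By the implicit function theorem and (4.1), both diagonal entries vanish along real-analytic functions
$$s(\varepsilon)=-\omega_0+O(\varepsilon^2),\qquad \alpha(\varepsilon)=\alpha_0+O(\varepsilon^2).$$

The function $\varepsilon^{-2p}\det\mathcal N\big(s(\varepsilon)+\varepsilon^pw,\alpha(\varepsilon),\varepsilon\big)$ is then holomorphic for bounded $w$ and small $\varepsilon$. At $\varepsilon=0$ it equals $-4\omega_0\omega_pw^2-\beta_p^2$. Its zeros are simple, so they persist:
$$w=\pm\frac{i\beta_p}{2\sqrt{\omega_0\omega_p}}+O(\varepsilon).$$
Since $\lambda=i(c\mu_0-s)$ and $\beta_p$ is real, Theorem 4 follows with
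$$C_p(\xi_0)=\frac{|\beta_p|}{2\sqrt{\omega_0\omega_p}}.\qquad ∎$$

## 5. Proof of Theorem 3

We return to the notation of Section 3. The function $P=\Omega/r^2+\varepsilon^2g_1$ is regular. At $r=\varepsilon=0$ it equals $\frac12(c_g\sin^2\theta-\gamma\cos^2\theta)$. This has a simple zero at $\theta_h=\arctan\sqrt{\gamma/c_g}$, with derivative $\sqrt{\gamma c_g}$, which is bounded below on $[h_0,\infty]$.

After decreasing $r_0$ and $\varepsilon_0$, the implicit function theorem gives a regular function $\Theta(r,\varepsilon)$, close to $\theta_h$, at which $P$ has a simple zero in $\theta$. On this curve $\Omega=-\varepsilon^2r^2g_1$. So the second factor in (1.4) equals $\varepsilon^2\Gamma_h(r,\varepsilon)$, where
$$\Gamma_h(r,\varepsilon)=(g_2-r^2g_1)\big|_{\theta=\Theta(r,\varepsilon)}.$$

For fixed $r>0$, this function is continuous in $(\varepsilon,h)$. For fixed $(\varepsilon,h)$, it is real-analytic in $r\in[0,r_0)$, *including at $r=0$*. Indeed, $\tau$ and $\kappa$ are real-analytic in $r$ when $h<\infty$, and both equal $r$ when $h=\infty$.

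**The function $\Gamma_h(\cdot,0)$ is not identically zero.** Fix $r>0$ and $\theta=\Theta(r,0)$. Then $\Omega=0$, so $\xi-\mathbf e\in\mathcal M_2$, with parameter $-\omega_-=s_*-c$.

At this $\xi$ we have $X=\varepsilon^2R^0$, and $\varpi(w)=w^2$ when $\varepsilon=0$. By (3.5) and (3.6), $g_1=R_{11}(0)$ and $g_2=R_{22}(0)$ at $\varepsilon=0$. At $w=0$ we also have $\omega_\pm+c\pm s=2\omega_\pm$. Hence (3.3) gives
$$\varepsilon^2\big(R_{22}(0)-r^2R_{11}(0)\big)=(JNJ)_{22}-(JNJ)_{11}=-\frac{N(1,-1)}{\sqrt{\omega_+\omega_-}},$$
where $N(1,-1)$ is the off-diagonal entry of $N$ in the Fourier basis.

Multiplication by $\phi_1$ conjugates $T(s,\xi)$ to $T(s-c,\xi-\mathbf e)$ and sends the modes $-1,1$ to $0,2$. So (4.1) yields
$$\Gamma_h(r,0)=-\frac{\beta_2(s_*-c)}{\sqrt{\omega_+\omega_-}}.$$
Along the curve, $s_*=c_gr\cos\theta_h+O(r^2)$ is not constant. By Proposition 7, for every $h$ there is $r_h\in(0,r_0)$ with $\Gamma_h(r_h,0)\ne0$.

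**Conclusion.** By continuity, $\Gamma_{h'}(r_h,\varepsilon)\ne0$ for $(h',\varepsilon)$ near $(h,0)$. Since $[h_0,\infty]$ is compact, there is $\varepsilon_1>0$ such that $\Gamma_h(\cdot,\varepsilon)\not\equiv0$ for all $h\ge h_0$ and $|\varepsilon|<\varepsilon_1$.

Fix such $h$ and $\varepsilon>0$. Analyticity at $r=0$ implies that $\Gamma_h(r,\varepsilon)\ne0$ for all sufficiently small $r>0$. For each such $r$, the first factor under the root in (1.4) changes sign at $\theta=\Theta(r,\varepsilon)$, while the second is nonzero there. Their product is therefore negative on an open arc on one side of $\Theta(r,\varepsilon)$, and $\operatorname{Re}\lambda_1^+>0$ on that arc. Finally, (1.4) shows that $\lambda_1^+=O(r)$. ∎
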